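\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\ind{\mathbf{1}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\CC{\mathcal{C}}
\def\NN{\mathcal{N}}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Diffusions on Peano continua]{Harnack inequality and transition densities for diffusions on arbitrary Peano continua}
\author{Claude}
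\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact, connected, locally connected metrizable space and let $\mu$ be a probability measure on $M$ with full support. We construct a $\mu$-symmetric strong Feller diffusion on $M$ which satisfies Harnack's inequality in every domain. We assume no doubling condition, no symmetry of the space and no bound on its dimension. Both connectivity hypotheses are necessary. If $M$ has a geodesic metric of finite box dimension, the transition density is continuous, strictly positive and bounded by a power of $t$. In general this holds, with the bound $t^{-1-\eps}$, after $\mu$ is reduced on a set of arbitrarily small measure. The change of measure cannot be avoided and the exponent $1$ cannot be lowered. It follows that every connected, locally connected, locally compact space with a countable base carries a Brelot harmonic sheaf.
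\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a \emph{Peano continuum}, that is, a compact, connected, locally connected metrizable space. We always assume that $M$ has more than one point. Examples include all connected self-similar sets \cite{Hat}, all compact length spaces, all closed connected topological manifolds and the Hilbert cube. Let $\mu$ be a Borel probability measure on $M$ with full support.

By a theorem of Bing \cite{Bin}, the topology of $M$ is induced by a geodesic metric. We fix any such metric $d$ and write $B(x,r)$ for its open balls. Let $\NN(r)$ be the largest cardinality of a set whose points are at mutual distances at least $r$. The upper box dimension of $(M,d)$ is
\[
\alpha:=\limsup_{r\to0}\frac{\log \NN(r)}{\log (1/r)}\in[1,\infty].
\]
No relation between $d$ and $\mu$ is assumed.

By a \emph{diffusion} we mean a Markov process $\{X_t,\ t\ge0,\ \PP^x,\ x\in M\}$ which has infinite lifetime and continuous paths from every starting point. Set $P_tf(x)=\EE^xf(X_t)$. The diffusion is \emph{strong Feller} if $P_tf$ is continuous for all bounded Borel $f$ and all $t>0$. It is \emph{irreducible} if for every $x$ and every non-empty open set $O$ we have $P_t\ind_O(x)>0$ for some $t$.

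Let $\tau_D$ denote the exit time from $D$. A continuous function $h$ on an open set $U$ is \emph{harmonic} if $h(x)=\EE^xh(X_{\tau_D})$ whenever $D$ is open, $x\in D$, $\overline D\subset U$ and $\overline D\ne M$. We say that the diffusion satisfies \ref{H} if for every connected open set $U$ and every compact $K\subset U$ there exists $C>0$ such that
\begin{equation}\label{H}
\max_Kh\le C\min_Kh \tag*{$(H)$}
\end{equation}
for all non-negative harmonic functions $h$ on $U$. A connected open set $D$ with non-empty boundary is \emph{regular} if every $f\in C(\partial D)$ has a unique continuous extension to $\overline D$ which is harmonic in $D$, and this extension is non-negative when $f$ is. The harmonic functions form a \emph{Brelot sheaf} \cite{Bre} if
\begin{enumerate}[(B1)]
\item harmonicity is a local property;
\item the regular sets form a base of the topology;
\item on a connected open set, an increasing limit of harmonic functions is either harmonic or identically infinite.
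\end{enumerate}

We prove two theorems. The first is the existence of a diffusion with all these properties.

\begin{theorem}\label{t-main}
Let $M$ be a Peano continuum and let $\mu$ be a Borel probability measure on $M$ with full support. Then there is a regular, strongly local Dirichlet form $(\E,\F)$ on $L^2(M,\mu)$ whose semigroup is that of an irreducible strong Feller diffusion. This diffusion satisfies \ref{H}, and its harmonic functions form a Brelot sheaf.
\end{theorem}

The second concerns the transition density. We say that a diffusion which is symmetric with respect to a measure $m$ satisfies \ref{TD} if it has a transition density $p_t(x,y)$ with respect to $m$ which is continuous and strictly positive on $(0,\infty)\times M\times M$, and there exists $C>0$ such that
\begin{equation}\label{TD}
p_t(x,y)\le Ct^{-\gamma} \tag*{$(TD(\gamma))$}
\end{equation}
for all $t\in(0,1]$ and all $x,y\in M$.

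\begin{theorem}\label{t-density}
The form in Theorem \ref{t-main} can be chosen so that the following hold.
\begin{enumerate}[(a)]
\item If $\alpha<\infty$, in particular if $d$ is doubling, then the diffusion satisfies \ref{TD} for every $\gamma>\alpha+1$.
\item In all cases, for every $\delta>0$ there is a Borel function $\omega:M\to(0,1]$ with $\mu(\omega\ne1)<\delta$ and the following property. The closure in $L^2(M,\omega\mu)$ of the restriction of $\E$ to a core defines a diffusion which has the properties in Theorem \ref{t-main} and satisfies \ref{TD} for every $\gamma>1$.
\end{enumerate}
\end{theorem}

These theorems determine exactly which spaces carry such a process.

\begin{cor}\label{c-char}
\begin{enumerate}[(a)]
\item For a compact metrizable space with more than one point, the following are equivalent: it is connected and locally connected; it carries an irreducible strong Feller diffusion; it carries a diffusion with a symmetric, continuous, strictly positive transition density with respect to a finite measure of full support.
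\item Every connected, locally connected, locally compact Hausdorff space with a countable base and more than one point carries a Brelot sheaf containing the constants.
\end{enumerate}
\end{cor}

\begin{rem}
The diffusion depends on many choices. We do not claim that it is canonical, or that it is self-similar when $M$ is. The constant in \ref{H} is not claimed to be scale invariant.
\end{rem}

Our starting point is the work of Murugan and Saloff-Coste \cite{MS}, which extends that of Bass and Levin \cite{BL}. They show that for long range random walks of index $\beta<2$, a Harnack inequality and sharp transition probability estimates require nothing of the space beyond regular volume growth; see also \cite{CKW}. They point out that strong additional hypotheses on the space enter once $\beta\ge2$, when the motion becomes essentially local, and again when the decay of the kernel is no longer polynomial. We ask what a space must satisfy for a local process with a Harnack inequality and a continuous kernel to exist at all.

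Earlier existence results use special structure. Diffusions have been built on the Sierpi\'nski gasket \cite{BP}, on many other finitely ramified fractals \cite{Kig2}, on dendrites \cite{Kig1}, on symmetric carpets \cite{KZ,BB,CQ} and on Laakso-type spaces \cite{Mur2}. Sturm \cite{Stu} obtains a local form on a general metric measure space as a limit of long range forms. This limit can vanish, and its regularity is proved under a measure contraction property. The characterizations of heat kernel bounds, including the recent solution of the resistance conjecture \cite{Eri}, start from a given Dirichlet form. In infinite dimension, Brelot sheaves were constructed on the infinite torus by Berg and by Bendikov \cite{Ber,Ben}. The closest result that we know is due to Bendikov and Saloff-Coste \cite{BS}, who prove Corollary \ref{c-char}(b), with an invariant sheaf, when the space is a group. Our results need no such structure. They apply, for instance, to the topological $4$-manifolds of \cite{DS}, which have no Lipschitz structure.

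Three natural strengthenings of Theorem \ref{t-density} are false.
\begin{enumerate}[(A)]
\item Can the exponent $1$ be lowered? If $M$ has topological dimension at least two, then no symmetric diffusion given by a regular form satisfies \ref{TD} with $\gamma<1$. See Proposition \ref{p-exponent}.
\item Can one always take $\omega=1$? There are a Peano continuum in the plane and a measure on it for which no such diffusion has a bounded transition density. See Proposition \ref{p-ladder}.
\item Can one obtain matching two-sided bounds in a suitable metric? On the same continuum, two-sided sub-Gaussian bounds fail for every metric and every doubling measure. See Remark \ref{r-subg}.
\end{enumerate}

The diffusion is a limit of random walks on finer and finer tilings of $M$. The difficulty is to make potentials continuous, since there is no bound on the number of cells that meet at a point. We resolve it by an operation which separates two touching cells by a thin layer of new cells. Each new cell is wired equally to the two old ones, so it carries the mean of their potentials. Finitely many such operations reduce the largest jump of a function between touching cells by the factor $2/3$, whatever the dimension. In this way the Green function is built up as in L\'evy's midpoint construction of Brownian motion. The use of partitions into connected pieces goes back to Bing \cite{Bin}, and the passage from almost compatible networks to a form is modelled on Kigami \cite{Kig1,Kig2}.

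Here is the plan. Section \ref{s-tile} contains the two operations on tilings. In Section \ref{s-net} we put conductances on the tilings and construct the Green function. The diffusion is obtained in Section \ref{s-diff}, and Section \ref{s-harnack} completes the proof of Theorem \ref{t-main}. Theorem \ref{t-density} and Corollary \ref{c-char} are proved in Section \ref{s-density}. Section \ref{s-sharp} treats (A)--(C).

\section{Tilings}\label{s-tile}

This section is purely geometric. A \emph{continuum} is a non-empty compact connected set, possibly a point. For $E\subset M$ we write $N_r(E)=\{x:d(x,E)\le r\}$.

Let $V\subset M$ be a finite set of \emph{labels}. Suppose that for each $v\in V$ we are given a continuum $K_v\ni v$, called a \emph{core}, and a real number $a_v$. Define
\[
\rho_v=d(\cdot,K_v)+a_v,\qquad \rho=\min_{v\in V}\rho_v,\qquad A_v=\{\rho_v=\rho\},\qquad U_v=M\setminus\bigcup_{w\ne v}A_w.
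\]
The \emph{cells} $A_v$ are closed and cover $M$. Two distinct labels $u,v$ are \emph{adjacent} if $A_u\cap A_v\neq\emptyset$. They are \emph{linked} if some point of $A_u\cap A_v$ lies in no other cell. A \emph{chain} is a finite sequence of labels in which consecutive terms are linked.

\begin{definition}
These data form a \emph{tiling} if
\begin{enumerate}[(T1)]
\item $K_v\subset U_v$ and $A_v=\overline{U_v}$ for all $v$;
\item $\mu(|\rho_u-\rho_v|\le r)=O(r)$ as $r\to0$, for all $u\ne v$;
\item for every connected open set $O$, any two labels whose cells meet $O$ are joined by a chain of labels whose cells meet $O$.
\end{enumerate}
\end{definition}

The functions $\rho_w$ are $1$-Lipschitz. Therefore, if $x\in U_v$ and $y$ lies on a shortest path from $x$ to $K_v$, then
\begin{equation}\label{e-star}
y\in U_v\quad\text{and}\quad\rho(x)=\rho(y)+d(x,y).
\end{equation}
In particular, in a tiling every $U_v$ is connected.

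\begin{lemma}\label{l-generic}
Let $K_v\ni v$, $v\in V$, be pairwise disjoint continua and let $s>0$. Then there is a tiling with these cores such that
\begin{equation}\label{e-near}
d(x,K_v)\le \min_w d(x,K_w)+s
\end{equation}
for all $v\in V$ and all $x\in A_v$.
\end{lemma}

\begin{proof}
We may assume that $|V|\ge2$ and that $s$ is smaller than the distance between any two cores. Then every $a\in[0,s]^V$ gives \eqref{e-near} and $K_v\subset U_v$. We show that almost every such $a$ gives the other properties.

Fix $v$ and put $F=\min_{w\ne v}\rho_w-d(\cdot,K_v)$, which does not depend on $a_v$. Then $A_v=\{F\ge a_v\}$ and $U_v=\{F>a_v\}$. If $A_v\neq\overline{U_v}$, then $a_v=\sup_OF$ for some $O$ in a fixed countable base of $M$. This confines $a$ to countably many graphs of continuous functions, and (T1) follows.

Property (T2) holds whenever the distribution function of $d(\cdot,K_u)-d(\cdot,K_v)$ under $\mu$ is differentiable at $a_v-a_u$. This is so for almost every $a$.

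For (T3), fix a countable dense subset of $M$ and one geodesic between each pair of its points. If one of these geodesics meets three distinct cells $A_u,A_v,A_w$ at the same point, then $(a_v-a_u,a_w-a_u)$ lies on a Lipschitz curve in $\R^2$ which does not depend on $a$. So for almost every $a$ this never happens. Suppose now that $A_u$ and $A_v$ meet a connected open set $O$. By (T1), some concatenation $\Pi\subset O$ of the chosen geodesics joins $U_u$ to $U_v$. The closed sets $A_w\cap\Pi$ cover the connected set $\Pi$, and when two of them meet, their labels are linked. This gives the chain.
\end{proof}

\begin{definition}
A tiling with labels $V'\supset V$ and cells $A'_y$ is an \emph{$\eta$-refinement} of a tiling with labels $V$ if each $y\in V'$ is assigned one or two \emph{parents} in $V$, each $v\in V$ is its own only parent, and $A'_y\subset N_\eta(A_v)$ for every parent $v$ of $y$. For $f:V\to\R$, we let $Qf(y)$ be the mean of $f$ over the parents of $y$.
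\end{definition}

Links survive refinement in the following sense.

\begin{lemma}\label{l-persist}
Let $u,v$ be linked in a tiling. If $\eta$ is small enough, then every $\eta$-refinement contains a chain from a label whose only parent is $u$ to a label whose only parent is $v$, along which all parents belong to $\{u,v\}$.
\end{lemma}

\begin{proof}
There is a ball $O$, centered in $A_u\cap A_v$, at positive distance from all other cells. Pick $x_u\in O\cap U_u$ and $x_v\in O\cap U_v$. For small $\eta$, every new cell meeting $O$ has its parents in $\{u,v\}$, and a new cell containing $x_u$ (or $x_v$) has only the parent $u$ (or $v$). Apply (T3) to the refinement.
\end{proof}

The first operation makes the cells small.

\begin{lemma}[Splitting]\label{l-split}
For all small $\eta>0$, a given tiling has an $\eta$-refinement such that
\begin{enumerate}[(a)]
\item every new label has one parent, and every new cell has diameter at most $\eta$;
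\item any two children of $v$ are joined by a chain of children of $v$;
\item if $u,v$ were linked, then some child of $u$ is linked to some child of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T1) and \eqref{e-star}, adding finitely many shortest paths to $K_v$ gives a continuum $L_v\subset U_v$ with $A_v\subset N_{\eta/4}(L_v)$. Choose $s<\eta/8$ so that the sets $L_v$ are more than $4s$ apart. Let $V'_v\subset L_v$ be a finite set which contains $v$ and satisfies $L_v\subset N_s(V'_v)$. Its points are the children of $v$. Apply Lemma \ref{l-generic} with the points of $\bigcup_vV'_v$ as cores.

By \eqref{e-near}, each new cell lies within $\eta/4+2s\le\eta/2$ of its label, which gives (a). The connected open set $\{d(\cdot,L_v)<s\}$ contains $V'_v$. By \eqref{e-near}, a new cell which meets this set has its label within $4s$ of $L_v$, and hence in $V_v'$. So (b) follows from (T3). Lemma \ref{l-persist} gives (c).
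\end{proof}

The second operation separates two adjacent cells. For adjacent $u,v$, set
\[
I=A_u\cap A_v,\qquad W(r)=\{\rho_u\vee\rho_v\le\rho+6r\}.
\]
The compact sets $W(r)$ decrease to $I$ as $r\downarrow0$, and $I$ meets no core.

\begin{lemma}[Bisection]\label{l-bisect}
Let $u,v$ be adjacent, let $\eta>0$ be small, and let $r>0$ be small depending on $\eta$. There is an $\eta$-refinement with $V'=V\cup\{z_1,\dots,z_k\}$, where $1\le k\le\NN(r)$ and each $z_i$ has the parents $u$ and $v$, such that
\begin{enumerate}[(a)]
\item $u$ and $v$ are no longer adjacent;
\item the cells $A'_{z_i}$ are pairwise disjoint, and $N_r(A'_{z_i})\subset W(r)$;
\item each $z_i$ is linked to $u$ and to $v$;
\item every linked pair other than $\{u,v\}$ remains linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r$ so small that $W(r)$ lies in $N_\eta(I)$ and meets no core. Cover $I$ by at most $\NN(r)$ open balls of radius $r$ centered in $I$, and let $Z$ be the union of their closures. Removing $Z$ may disconnect the old cells, so we also remove the points which lie behind $Z$. Set
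\[
S=\{x:\rho(x)=\rho(y)+d(x,y)\text{ for some }y\in Z\}.
\]
This compact set contains $Z$. If $x,y$ are as in its definition, then every geodesic from $x$ to $y$ lies in $S$. Hence $S$ has finitely many components $S_1,\dots,S_k$, each of which contains one of the balls. For such $x,y$ we also have
\[
\rho_u(x)\le\rho_u(y)+d(x,y)\le\rho(y)+2r+d(x,y)=\rho(x)+2r,
\]
and likewise for $v$. Therefore $N_{2r}(S)\subset W(r)$.

Put $E_w=U_w\setminus S$ for $w\in V$, so that $K_w\subset E_w$. Let $x\in U_w$, and suppose that a shortest path from $x$ to $K_w$ contains a point $x'\in S$. By \eqref{e-star}, for some $y\in Z$,
\[
\rho(x)=\rho(y)+d(y,x')+d(x',x)\ge\rho(y)+d(x,y).
\]
Equality holds because $\rho$ is $1$-Lipschitz, so $x\in S$. Thus shortest paths from $E_w$ to $K_w$ stay in $E_w$. For any $s>0$ we can therefore find continua $L_w$ with $K_w\subset L_w\subset E_w\subset N_s(L_w)$.

Choose $z_i\in S_i$ and apply Lemma \ref{l-generic} to the cores $L_w$ and $S_i$. Since $S\cup\bigcup_wE_w$ is dense, \eqref{e-near} gives
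\begin{equation}\label{e-newcells}
A'_w\subset N_{2s}(E_w),\qquad A'_{z_i}\subset N_{2s}(S_i).
\end{equation}
The closures of $E_u$ and $E_v$ are disjoint, because $I$ lies in the interior of $S$. So for small $s$ we obtain an $\eta$-refinement satisfying (a) and (b). Lemma \ref{l-persist} gives (d).

It remains to prove (c). By (T1), the connected set $U_u$ meets $S_i$, and it is not contained in $S_i$. Pick $x\in U_u\cap\partial S_i$ and a ball $B(x,2t)\subset U_u$ which meets no other $S_j$. Pick also $x'\in B(x,t)\setminus S_i$. By \eqref{e-newcells}, for small $s$ the only new cells meeting $B(x,t)$ are $A'_u$ and $A'_{z_i}$, and we have $x\in A'_{z_i}$ and $x'\in A'_u$. By (T3), $u$ and $z_i$ are linked. The same argument applies to $v$.
\end{proof}

\section{Random walks on tilings and the Green function}\label{s-net}

We now define the approximating random walks. A \emph{network} on a tiling is a symmetric function $c\ge0$ on pairs of labels, positive only on linked pairs, such that the graph $\{c>0\}$ is connected.

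Fix $o\in M$. We shall construct tilings with labels $V_0=\{o\}\subset V_1\subset\cdots$, cells $A^n_v$ and networks $c_n$. For a function $f$ whose domain contains $V_n$, set
\[
\E_n(f)=\frac12\sum_{u,v\in V_n}c_n(u,v)(f(u)-f(v))^2,\qquad \E_n^o(f)=\E_n(f)+f(o)^2.
\]
Let $G_n$ be the inverse of the matrix of the positive definite form $\E^o_n$ on $\R^{V_n}$. Note that $G_n(\cdot,o)=1$. We write $Q_n$ for the map $Q$ from $\R^{V_n}$ to $\R^{V_{n+1}}$, and we put
\begin{gather*}
\osc_nf=\max\{|f(u)-f(v)|:A^n_u\cap A^n_v\ne\emptyset\},\\
\eps_n=\frac{2^{-n-1}}{\max_{j\le n}\norm{G_j^{-1}}_{\ell^\infty\to\ell^1}}\le2^{-n-1}.
\end{gather*}
If $\alpha<\infty$, we fix a strictly increasing sequence $\ell_n\ge1$ with limit $1+1/\alpha$. If $\alpha=\infty$, we set $\ell_n=1$.

\begin{prop}\label{p-net}
The tilings and networks can be chosen, together with numbers $0<\sigma_{n+1}\le\eta_n\le\sigma_n/2$, so that the following hold for all $n$.
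\begin{enumerate}[(N1)]
\item Tiling $n+1$ is an $\eta_n$-refinement of tiling $n$. Disjoint cells of tiling $n$ are more than $3\sigma_n$ apart.
\item $\E_n(g)\le(1+\eps_n)\E_{n+1}(g)$ and $\E_{n+1}(Q_nf)\le(1+\eps_n)\E_n(f)$ for all $f,g$.
\item There are a possibly empty set $Z_n\subset V_{n+1}$ and numbers $b_z>0$, $z\in Z_n$, such that all entries of the matrix
\[
G_{n+1}-Q_nG_nQ_n^{\mathsf T}-\sum_{z\in Z_n}b_z\ind_z\otimes\ind_z
\]
are at most $\eps_n$ in absolute value.
\item The sets $W_z=N_{\sigma_{n+1}}(A_z^{n+1})$, $z\in Z_n$, are pairwise disjoint, and $b_z\,\mu(W_z)^{1/\ell_n}\le2^{-n}$. Their union $W^n$ is disjoint from $V_n$ and satisfies
\[
\mu(W^n\cap B(v,t))\le2^{-n-2}\mu(B(v,t))
\]
for all $v\in V_n$ and all $t>0$.
\item As $j\to\infty$, we have $\max_v\diam A^j_v\to0$ and $\osc_j(Q_{j-1}\cdots Q_nf)\to0$ for every $f\in\R^{V_n}$.
\end{enumerate}
\end{prop}

\begin{proof}
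Start with the single cell $M$ and $\sigma_0=1$. We describe two ways of going from $n$ to $n+1$ which respect (N1)--(N4). We then order them so as to obtain (N5). The number $\sigma_{n+1}$ is always chosen last, and as small as needed.

\emph{Splitting step.} Apply Lemma \ref{l-split} and let $Z_n=\emptyset$. For each pair with $c_n(u,v)>0$, select one linked pair consisting of a child of $u$ and a child of $v$, and give it the conductance $c_n(u,v)$. Give a conductance $\lambda\ge1$ to each linked pair with a common parent. This defines a network, and $\E_{n+1}(Q_nf)=\E_n(f)$.

By Lemma \ref{l-split}(b), we have $|g-Q_n(g|_{V_n})|^2\le C\lambda^{-1}\E_{n+1}(g)$, where $C$ does not depend on $\lambda$. The triangle inequality on the selected pairs gives
\[
\E_n(g)^{1/2}\le(1+C'\lambda^{-1/2})\,\E_{n+1}(g)^{1/2}.
\]
The column $G_{n+1}(\cdot,y)$ is the minimizer of $\E^o_{n+1}(g)-2g(y)$. As $\lambda\to\infty$, this minimizer and its energy stay bounded, so each limit point has the form $Q_nf$. Comparison with other functions of this form shows that $f$ minimizes $\E_n^o(f)-2Q_nf(y)$. Hence $G_{n+1}\to Q_nG_nQ_n^{\mathsf T}$. Thus (N2) and (N3) hold for large $\lambda$.

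\emph{Bisection step for an adjacent pair $u,v$.} For $\delta>0$, let $G_n^\delta$ be the inverse matrix of the form $\E_n^o(f)+\delta(f(u)-f(v))^2$. The network is connected, so we can fix $\delta$ such that $\delta(f(u)-f(v))^2\le\eps_n\E_n(f)$ for all $f$, and $|G_n^\delta-G_n|\le\eps_n$ entrywise. Put $\kappa=c_n(u,v)+\delta$.

Fix a small $\eta_n$ and apply Lemma \ref{l-bisect}, with $r$ to be chosen below. Let $Z_n=\{z_1,\dots,z_k\}$ and require $\sigma_{n+1}\le r$. Then the sets $W_z$ are disjoint and lie in $W(r)$. The numbers
\[
\theta_z=\frac1{2k}+\frac{\mu(W_z)}{2\mu(W^n)},\qquad z\in Z_n,
\]
have sum one. Delete the edge $\{u,v\}$, keep all other edges, and set
\[
c_{n+1}(u,z)=c_{n+1}(v,z)=2\kappa\theta_z,\qquad z\in Z_n.
\]
This is a network by Lemma \ref{l-bisect}(c),(d), and
\[
\E_{n+1}(g)=\E_n(g)+\delta(g(u)-g(v))^2+\sum_{z\in Z_n}4\kappa\theta_z\Bigl(g(z)-\frac{g(u)+g(v)}2\Bigr)^2 .
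\]
This identity gives (N2). It also shows that $G_{n+1}=Q_nG^\delta_nQ_n^{\mathsf T}+\sum_zb_z\ind_z\otimes\ind_z$ with $b_z=(4\kappa\theta_z)^{-1}$, which gives (N3).

By (T2), $\mu(W(r))=O(r)$. Hence, by the choice of $\ell_n$,
\[
b_z^{\ell_n}\mu(W_z)\le\Bigl(\frac{\NN(r)}{2\kappa}\Bigr)^{\ell_n-1}\frac{\mu(W(r))}{2\kappa}\longrightarrow0\qquad\text{as }r\to0.
\]
For all small $r$, the set $W(r)$ is at distance at least some fixed $t_0>0$ from $V_n$. Since $\mu$ has full support, we can also arrange that $\mu(W(r))\le2^{-n-2}\mu(B(w,t_0))$ for all $w\in V_n$. Thus (N4) holds for small $r$.

\emph{The order of the steps.} By (N1), if two cells of tiling $n+1$ meet, then each parent of one is equal or adjacent to each parent of the other. Therefore
\begin{equation}\label{e-oscmono}
\osc_{n+1}Q_nf\le\osc_nf.
\end{equation}
We claim that for a given $f\in\R^{V_n}$, finitely many bisection steps reduce $\Omega=\osc_nf$ to at most $2\Omega/3$. Denote the successive extensions of $f$ again by $f$, and call an adjacent pair \emph{bad} if $|f(u)-f(v)|>2\Omega/3$. Bisect a bad pair $u,v$. This pair ceases to be adjacent, and no two old labels become adjacent. If a new label $z$ is adjacent to an old label $w$, then both $f(u)$ and $f(v)$ lie in $[f(w)-\Omega,f(w)+\Omega]$. Hence their mean $f(z)$ satisfies
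\[
|f(z)-f(w)|\le\Omega-\tfrac12|f(u)-f(v)|<2\Omega/3.
\]
So the number of bad pairs decreases, which proves the claim.

We now proceed in rounds. A round which begins at stage $n$ starts with a splitting step. It then applies the claim in turn to the current extension of each of the finitely many functions $\ind_v\in\R^{V_j}$, $v\in V_j$, $j\le n$. By \eqref{e-oscmono} and linearity, the second assertion of (N5) holds. The first holds by Lemma \ref{l-split}(a), because step $n$ increases the largest diameter by at most $2\eta_n$ and $\sum_n\eta_n<\infty$.
\end{proof}

By (N5), the set $V_*=\bigcup_nV_n$ is dense in $M$. The maps $Q_j$, $j\ge n$, extend each $f\in\R^{V_n}$ to a function $H_nf$ on $V_*$.

\begin{lemma}\label{l-ext}
The function $H_nf$ extends continuously to $M$. The functions $H_n\ind_v$, $v\in V_n$, form a partition of unity, and $H_n\ind_v$ vanishes outside $N_{\sigma_n}(A^n_v)$. For $f\in C(M)$, the functions $H_nf:=H_n(f|_{V_n})$ converge uniformly to $f$.
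\end{lemma}

\begin{proof}
Let $j\ge n$ and $x\in V_*$. Since $\sum_{i\ge j}\eta_i\le\sigma_j$, the number $H_nf(x)$ is a convex combination of the values $H_nf(v)$ with $v\in V_j$ and $x\in N_{\sigma_j}(A^j_v)$. Let $y\in V_*$ satisfy $d(x,y)\le\sigma_j$. Each cell which occurs for $x$ is within $3\sigma_j$ of each cell which occurs for $y$, so these cells meet by (N1). Thus
\[
|H_nf(x)-H_nf(y)|\le\osc_j(Q_{j-1}\cdots Q_nf).
\]
By (N5), $H_nf$ is uniformly continuous. The second assertion follows from the case $j=n$, and the third from the second and (N5).
\end{proof}

Define continuous symmetric kernels on $M\times M$ by
\[
g_n=\sum_{u,v\in V_n}G_n(u,v)\,H_n\ind_u\otimes H_n\ind_v,\qquad
\Theta_n=\sum_{z\in Z_n}b_z\,H_{n+1}\ind_z\otimes H_{n+1}\ind_z.
\]
Since $H_{n+1}Q_n=H_n$, (N3) gives $g_{n+1}=g_n+\Theta_n+\Delta_n$ with $|\Delta_n|\le\eps_n$. As $g_0=1$ and $\Theta_n\ge0$, we may define the \emph{Green function}
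\begin{equation}\label{e-green}
G=\lim_ng_n=1+\sum_n\Delta_n+\sum_n\Theta_n\in[0,\infty].
\end{equation}
Set $F_k=M\setminus\bigcup_{n\ge k}W^n$.

\begin{prop}\label{p-green}
The kernel $G$ is symmetric, $G(\cdot,o)=1$, and the following hold.
\begin{enumerate}[(a)]
\item $G$ is finite and continuous off the diagonal.
\item $\sup_x\norm{G(x,\cdot)-g_n(x,\cdot)}_{L^\ell(\mu)}\to0$ for $\ell=1$ and for $1\le\ell<1+1/\alpha$.
\item On $M\times F_k$, the kernels $g_n$ converge uniformly, and $G$ agrees there with a continuous function on $M\times M$. Moreover $V_k\subset F_k$, $\mu(F_k)\uparrow1$, and $\mu(F_k\cap B(v,t))>0$ for all $v\in V_k$ and $t>0$.
\item The functions $G(\cdot,v)$, $v\in V_*$, span a dense subspace of $C(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{l-ext}, $\Theta_n\le\sum_{z\in Z_n}b_z\ind_{W_z\times W_z}$. The diameters of the sets $W_z$ tend to zero, so the last sum in \eqref{e-green} is locally finite off the diagonal. This proves (a). By (N4), $\norm{\Theta_n(x,\cdot)}_{L^{\ell_n}(\mu)}\le2^{-n}$, which proves (b). For $n\ge k$ the kernel $\Theta_n$ vanishes on $M\times F_k$, and the rest of (c) follows from (N4).

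For (d), let $f\in C(M)$ and $a=G_n^{-1}(f|_{V_n})$, so that $\sum_va(v)g_n(\cdot,v)=H_nf$. For $v\in V_n$ we have $|G(\cdot,v)-g_n(\cdot,v)|\le\sum_{j\ge n}\eps_j$. By the definition of $\eps_j$,
\[
\Bigl\lVert\sum_{v\in V_n}a(v)G(\cdot,v)-H_nf\Bigr\rVert_\infty\le2^{-n}\norm f_\infty .
\]
Now use Lemma \ref{l-ext}.
\end{proof}

\section{Construction of the diffusion}\label{s-diff}

In this section and the next, $m=\omega\mu$, where $\omega:M\to(0,1]$ is any Borel function. Theorem \ref{t-main} is the case $\omega=1$. We write $\norm\cdot_q$ for the norm of $L^q(m)$, $\bar f$ for the $m$-mean of $f$, and $G\varphi(x)=\int G(x,y)\varphi(y)\,dm(y)$. By Proposition \ref{p-green}(b), the map $x\mapsto G(x,\cdot)$ is continuous from $M$ to $L^1(m)$. So $G$ maps $L^\infty(m)$ into $C(M)$, and the functions $G(x,\cdot)$ are uniformly integrable.

By (N2), the limit $\E(f)=\lim_n\E_n(f)\in[0,\infty]$ exists for every $f\in C(M)$. With $\pi_k=\prod_{j\ge k}(1+\eps_j)$, which tends to $1$, we have
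\begin{equation}\label{e-mono}
\E_k(f)\le\pi_k\E_n(f)\quad(n\ge k),\qquad\E(H_kf)\le\pi_k\E_k(f).
\end{equation}
Let $\CC=\{f\in C(M):\E(f)<\infty\}$ and $\E^o(f)=\E(f)+f(o)^2$.

\begin{prop}\label{p-form}
The form $(\E,\CC)$ is closable in $L^2(m)$. Its closure $(\E,\F)$ is a regular, strongly local Dirichlet form, and $\E(1)=0$.
\end{prop}

\begin{proof}
For a signed measure $\nu$, the Cauchy--Schwarz inequality for $\E^o_n$ gives
\begin{equation}\label{e-cs}
\Bigl(\int H_nf\,d\nu\Bigr)^2\le\E_n^o(f)\iint g_n\,d\nu\,d\nu .
\end{equation}
Let $v\in V_k$, and let $\nu_{v,t}$ be the normalized restriction of $m$ to $F_k\cap B(v,t)$. Apply \eqref{e-cs} to $f-f(o)$ and $\nu=\delta_v-\nu_{v,t}$, and let $n\to\infty$. By Proposition \ref{p-green}(c),
\[
\Bigl(f(v)-\int f\,d\nu_{v,t}\Bigr)^2\le\zeta_v(t)\,\E(f)
\]
for all $f\in\CC$, where $\zeta_v(t)\to0$ as $t\to0$. Suppose that $(f_j)$ is $\E$-Cauchy and tends to $0$ in $L^2(m)$. The last inequality shows that $f_j\to0$ pointwise on $V_*$. By \eqref{e-mono},
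\[
\E_k(f_j)=\lim_i\E_k(f_j-f_i)\le\pi_0\limsup_i\E(f_j-f_i)
\]
for all $k$. Hence $\E(f_j)\to0$, and the form is closable.

Normal contractions do not increase $\E$, so the closure is a Dirichlet form \cite[Theorem 3.1.1]{FOT}. It is regular, since $\CC$ is dense in $C(M)$ by \eqref{e-mono} and Lemma \ref{l-ext}. Edges of $c_n$ join adjacent labels, so their lengths tend to zero. Thus $\E(f,g)=0$ whenever $f,g\in\CC$ have disjoint supports, and the jumping measure in the Beurling--Deny formula \cite[Theorem 3.2.1]{FOT} vanishes. So does the killing measure, because $\E(1)=0$.
\end{proof}

Let $L$ be the generator of $(\E,\F)$ and let $R_\lambda=(\lambda-L)^{-1}$.

\begin{lemma}\label{l-inverse}
If $\varphi$ is bounded and $\bar\varphi=0$, then $-LG\varphi=\varphi$. The kernel of $L$ consists of the constants.
\end{lemma}

\begin{proof}
The functions $u_n=\int g_n(\cdot,y)\varphi(y)\,dm(y)$ converge uniformly to $u=G\varphi$. By the definition of $g_n$, for all $f\in\CC$,
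\[
\E^o_n(u_n)=\int\varphi u_n\,dm,\qquad \E^o_n(f)-2\int\varphi H_nf\,dm\ge-\int\varphi u_n\,dm.
\]
The first relation and \eqref{e-mono} give $\E_k^o(u)\le\pi_k\int\varphi u\,dm$. Hence $u\in\CC$ and $\E^o(u)\le\int\varphi u\,dm$. Passing to the limit in the second relation, we see that $u$ minimizes $\E^o(f)-2\int\varphi f\,dm$ over $\CC$. So $\E^o(u,f)=\int\varphi f\,dm$. The choice $f=1$ gives $u(o)=0$, and the first assertion follows. If $Lf=0$, then $f$ is orthogonal to every such $\varphi$, so it is constant.
\end{proof}

\begin{prop}\label{p-feller}
The semigroup of $(\E,\F)$ is that of an irreducible strong Feller diffusion.
\end{prop}

\begin{proof}
If $\varphi$ is bounded, then $\psi=\varphi-\lambda R_\lambda\varphi$ is bounded and has mean zero. By Lemma \ref{l-inverse},
\begin{equation}\label{e-res}
R_\lambda\varphi=G\psi-\overline{G\psi}+\bar\varphi/\lambda\in C(M).
\end{equation}
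Let $\mathcal D$ consist of the functions $u=G\psi+c$, where $\psi$ is bounded with mean zero and $c\in\R$. For such $u$ we have $\norm{\lambda R_\lambda u-u}_\infty\le\norm\psi_\infty/\lambda$. Take for $\psi$ the density of $\nu_{v,t}-\nu_{o,t}$ and let $t\to0$. By Proposition \ref{p-green}(c), $G\psi$ converges uniformly to $G(\cdot,v)-1$. So $\mathcal D$ is dense in $C(M)$ by Proposition \ref{p-green}(d). By the Hille--Yosida theorem, $(R_\lambda)$ is the resolvent of a conservative Feller semigroup $(P_t)$, which agrees with $e^{tL}$ on $C(M)$.

Fix $t>0$, and let $\varphi$ be continuous with $|\varphi|\le1$. Put $\varphi^*=\sup_{t/2\le s\le t}|P_s\varphi|$. Since $\norm{LP_s}_{2\to2}\le1/s$, we have $\norm{\varphi^*}_2\le2\norm\varphi_2$. Also $|P_t\varphi|\le P_s\varphi^*$ for $s\le t/2$, and hence
\[
(1-e^{-t/2})\,|P_t\varphi|\le R_1\varphi^* .
\]
By \eqref{e-res} and uniform integrability, it follows that
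\begin{equation}\label{e-small}
\norm{P_t\varphi}_\infty\to0\quad\text{as}\quad\norm\varphi_2\to0\ \text{ with }|\varphi|\le1.
\end{equation}
Approximating the indicator of a compact $m$-null set from above, we find that all transition probabilities are absolutely continuous with respect to $m$. A bounded Borel function $f$ is the $m$-a.e.\ limit of a bounded sequence of continuous functions $f_j$. By \eqref{e-small}, $P_tf_j$ converges uniformly, and the limit is $P_tf$. This is the strong Feller property.

By strong locality, the paths of the Feller process are continuous from $m$-a.e.\ starting point \cite[Theorem 4.5.3]{FOT}. By absolute continuity, the Markov property and right continuity at time $0$, they are continuous from every starting point. Finally, for $f\in C(M)$, Lemma \ref{l-inverse} gives $P_sf\to\bar f$ in $L^2(m)$ as $s\to\infty$. The convergence is uniform by \eqref{e-small}, which proves irreducibility.
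\end{proof}

As for every Feller process on a compact metric space, we have
\begin{equation}\label{e-stay}
\lim_{t\to0}\ \sup_{x\in M}\PP^x(\tau_{B(x,r)}\le t)=0
\end{equation}
for all $r>0$.

\section{Harnack inequality}\label{s-harnack}

We deduce the Harnack inequality from the continuity of $G$ off the diagonal. Let $D$ be a non-empty open set with $\overline D\ne M$. Write $\tau=\tau_D$ and $G_D\varphi(x)=\EE^x\int_0^\tau\varphi(X_s)\,ds$.

\begin{lemma}\label{l-GD}
We have $\sup_x\EE^x\tau<\infty$. For bounded Borel $f$ and $\varphi$, the functions $x\mapsto\EE^xf(X_\tau)$ and $G_D\varphi$ are continuous in $D$. The operator $G_D$ has a kernel $G_D(x,y)$ with respect to $m$ which is symmetric and continuous on $\{(x,y)\in D\times D:x\ne y\}$. If $D$ is connected, this kernel is strictly positive there.
\end{lemma}

\begin{proof}
Let $\varphi_0$ be a bounded probability density which vanishes on $\overline D$, and put $\Gamma(x,y)=G(x,y)-G\varphi_0(x)$. For bounded $\varphi$ vanishing outside $D$, let $u=\int\Gamma(\cdot,y)\varphi(y)\,dm(y)$. By Lemma \ref{l-inverse}, $-Lu=\varphi-\varphi_0\int\varphi\,dm$. By the strong Feller property, the identity $P_tu-u=\int_0^tP_sLu\,ds$ holds at every point. Optional stopping gives
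\[
\EE^x\int_0^{\tau\wedge t}\varphi(X_s)\,ds=u(x)-\EE^xu(X_{\tau\wedge t}).
\]
The case $\varphi=\ind_D$ bounds $\EE^x\tau$. Letting $t\to\infty$, we obtain the kernel
\[
G_D(x,y)=\Gamma(x,y)-\EE^x\Gamma(X_\tau,y).
\]
For $h(x)=\EE^xf(X_\tau)$ we have $|h(x)-P_th(x)|\le2\norm f_{\sup}\PP^x(\tau\le t)$. So $h$ is continuous in $D$, by \eqref{e-stay} and the strong Feller property. The same then holds for $G_D\varphi$. By Proposition \ref{p-green}(a), $y\mapsto\Gamma(\cdot,y)$ is continuous from $D$ to $C(\partial D)$. Hence the kernel is jointly continuous off the diagonal. It is non-negative and symmetric there, because the operator $G_D$ is positive and $m$-symmetric and $m$ has full support.

Let $D$ be connected, and let $E\subset D$ satisfy $m(E)>0$. Put $Z=\{x\in D:G_D\ind_E(x)=0\}$, a relatively closed set. By the Markov property, $G_D\ind_{D\setminus Z}=0$ on $Z$. By symmetry, $G_D\ind_Z=0$ almost everywhere on the open set $D\setminus Z$, and hence everywhere on it. Therefore $\ind_Z=G_D\ind_Z/G_D1$ is continuous on $D$. Since $\int_DG_D\ind_E\,dm=\int_EG_D1\,dm>0$, we conclude that $Z=\emptyset$. Thus $G_D(x,\cdot)>0$ almost everywhere in $D$, for each $x\in D$.

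Finally, let $y\ne x$, and let $B$ be a ball centered at $y$ with $\overline B\subset D\setminus\{x\}$. Let $\varphi_r$ be the normalized indicator of $B(x,r)$. Then $G_D\varphi_r(y)\ge\EE^y[G_D\varphi_r(X_t);\,t<\tau_B]$. Letting $r\to0$, we get
\[
G_D(y,x)\ge\EE^y[G_D(X_t,x);\,t<\tau_B].
\]
For small $t$ the right side is positive, because the law of $X_t$ is absolutely continuous.
\end{proof}

We use a classical approximation of balayage. For an open set $O\subset D$, let $T_O=\int_0^\tau\ind_O(X_s)\,ds$. For bounded $f\ge0$ and $k>0$, the Markov property gives
\begin{equation}\label{e-bal}
\EE^x\bigl[(1-e^{-kT_O})f(X_\tau)\bigr]=G_D\varphi_k(x),
\end{equation}
where $\varphi_k(y)=k\ind_O(y)\,\EE^y[e^{-kT_O}f(X_\tau)]\ge0$.

\begin{prop}\label{p-harnack}
The diffusion satisfies \ref{H}.
\end{prop}

\begin{proof}
Let $x_0\in U$. Choose $D=B(x_0,4r)$ with $\overline D\subset U$ and $\overline D\ne M$; this ball is connected. Let $O=\{2r<d(x_0,\cdot)<3r\}$. By Lemma \ref{l-GD} and compactness, there exists $C>0$ such that $G_D(x,y)\le CG_D(x',y)$ for all $x,x'\in B(x_0,r)$ and all $y\in O$. Paths are continuous, so $T_O>0$ almost surely from every point of $B(x_0,r)$. If $h\ge0$ is harmonic in $U$, then \eqref{e-bal} with $f=h$ yields
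\[
h(x)=\lim_{k\to\infty}G_D\varphi_k(x)\le C\lim_{k\to\infty}G_D\varphi_k(x')=Ch(x').
\]
Since $U$ is connected, $K$ is covered by finitely many such balls $B(x_0,r)$ whose union is connected. This gives \ref{H}.
\end{proof}

\begin{prop}\label{p-brelot}
The harmonic functions form a Brelot sheaf.
\end{prop}

\begin{proof}
Let $h$ be harmonic near each point of $U$, and let $\overline D\subset U$ with $\overline D\neq M$. Choose $r>0$ such that $h$ is harmonic in $B(x,2r)$ for all $x\in\overline D$. Stop the process successively when it leaves $D$ or has moved a distance $r$ since the previous stop. Along these times $h(X)$ is a bounded martingale, and by path continuity the times eventually equal $\tau_D$. This proves (B1). Property (B3) follows by applying \ref{H} to differences.

For (B2), fix $x_0$ and a small $r>0$. Let $B$ be the interior of $\overline{B(x_0,r)}$, and let $O=B(x_0,r/2)$. For $y\in\partial B$, the ball $B'=B(y,r/2)$ is disjoint from $O$ and meets the open set $E=M\setminus\overline B$. For $x\in B\cap B'$ we have
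\[
\PP^x(\tau_B<\tau_{B'})\ge\frac{G_{B'}\ind_E(x)}{\sup G_{B'}1}.
\]
The right side is continuous and positive on $B'$ by Lemma \ref{l-GD}. By compactness, there is $\eps\in(0,1)$ such that from every point of $B$ near $\partial B$, the process leaves $B$ without visiting $O$ with probability at least $\eps$.

Apply \eqref{e-bal} in $B$ with $f=1$. We get $G_B\varphi_k\le1-\eps$ near $\partial B$ for all $k$, while $G_B\varphi_k(x_0)\to1$. Put $c=1-\eps/2$. For large $k$ and small $\delta>0$, the function $u=G_B(\varphi_k+\delta)$ satisfies $u(x_0)>c$, and $u<c$ near $\partial B$. Let $D$ be the component of $\{u>c\}$ which contains $x_0$. Then $\overline D\subset B$, and $u=c$ on $\partial D$. By the strong Markov property,
\[
\delta\,\EE^x\tau_D\le u(x)-c
\]
for $x\in D$, and this tends to $0$ as $x\to\partial D$. Together with \eqref{e-stay}, this shows that the harmonic function $x\mapsto\EE^xf(X_{\tau_D})$ extends any $f\in C(\partial D)$ continuously. Any continuous harmonic extension is given by this formula, as one sees by exhausting $D$. So $D$ is regular.
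\end{proof}

Theorem \ref{t-main} follows from Propositions \ref{p-form}, \ref{p-feller}, \ref{p-harnack} and \ref{p-brelot}.

\section{Transition density estimates}\label{s-density}

Both parts of Theorem \ref{t-density} come from integrability properties of $G$.

\begin{lemma}\label{l-ultra}
Let $1<q<\infty$ and $q'=q/(q-1)$. If $\sup_x\norm{G(x,\cdot)}_{q'}<\infty$, then the diffusion satisfies \ref{TD} with $\gamma=q$.
\end{lemma}

\begin{proof}
The operator $G$ is bounded from $L^q(m)$ to $C(M)$. Since $L$ is closed, Lemma \ref{l-inverse} extends to all $\varphi\in L^q\cap L^2$ of mean zero. By a theorem of Stein \cite[Chapter III]{Ste}, every symmetric Markov semigroup satisfies $\norm{LP_t}_{q\to q}\le C_q/t$. For bounded $f$ and $\psi=-LP_tf$, we therefore have $P_tf=G\psi-\overline{G\psi}+\bar f$. It follows that $\norm{P_t}_{q\to\infty}\le C/t$ for $t\le1$. By duality, $\norm{P_t}_{1\to q'}\le C/t$. Interpolating with the contraction property on $L^1$ and $L^\infty$, we obtain
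\[
\norm{P_t}_{a\to b}\le Ct^{-q(1/a-1/b)}\qquad\text{whenever }0\le 1/a-1/b\le1/q.
\]
Composing finitely many of these bounds gives $\norm{P_t}_{1\to\infty}\le Ct^{-q}$ for $t\le1$.

So $P_t$ is of trace class for all $t>0$. Let $(\phi_j)$ be an orthonormal basis of eigenfunctions of $-L$, with eigenvalues $\lambda_j$. For every $s>0$ we have $\norm{\phi_j}_\infty\le C_se^{s\lambda_j}$, and $\phi_j$ is continuous by the strong Feller property. Hence the series
\[
p_t(x,y)=\sum_je^{-\lambda_jt}\phi_j(x)\phi_j(y)
\]
defines a transition density which is jointly continuous and analytic in $t$. By Lemma \ref{l-inverse}, it tends to $1/m(M)$ as $t\to\infty$, and $p_t(y,y)\ge1/m(M)$.

If $p_s(x,y)>0$, then the Chapman--Kolmogorov equation and continuity give $p_t(x,y)>0$ for all $t>s$. So a zero of $t\mapsto p_t(x,y)$ would force this function to vanish on an interval, and hence identically. This is impossible.
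\end{proof}

\begin{proof}[Proof of Theorem \ref{t-density}]
If $q>\alpha+1$, then $q'<1+1/\alpha$. So (a) follows from Proposition \ref{p-green}(b) and Lemma \ref{l-ultra}.

For (b), let $G^*(y)=\sup_xG(x,y)$. By Proposition \ref{p-green}(c), this lower semicontinuous function is finite $\mu$-a.e. Choose $\Lambda$ with $\mu(G^*>\Lambda)<\delta$. Put $\omega=1\wedge e^{\Lambda-G^*}$ where $G^*$ is finite, and $\omega=1$ elsewhere. Then $G^*\in L^{q'}(\omega\mu)$ for every $q>1$. Sections \ref{s-diff} and \ref{s-harnack} and Lemma \ref{l-ultra} apply to $m=\omega\mu$ and the core $\CC$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-char}]
In (a), the first condition implies the third by Theorem \ref{t-density}(b), and the third clearly implies the second. Assume the second. A continuous path cannot leave a set which is both open and closed, so the space is connected.

Let $K$ be the component of $x$ in the closure of $B=B(x,r)$, for any compatible metric. By \eqref{e-stay}, there is $t>0$ such that $\PP^y(\tau_B\le t)\le1/4$ for all $y\in B(x,r/2)$. In particular $P_t\ind_K(x)\ge3/4$. By the strong Feller property, $P_t\ind_K(y)>1/2$ for all $y$ near $x$. For such $y$, some path from $y$ reaches $K$ without leaving $B$, so $y\in K$. Thus every point has arbitrarily small connected neighborhoods, and the space is locally connected.

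In (b), the compact case is Theorem \ref{t-main}. Otherwise the one-point compactification is a metrizable continuum. It is a Peano continuum, because a continuum cannot fail to be locally connected at exactly one point \cite[Chapter V]{Nad}. Restrict the sheaf given by Theorem \ref{t-main} to the original space.
\end{proof}

\section{Sharpness of the results}\label{s-sharp}

We end with the assertions (A)--(C) of the introduction. In this section $(\E,\F)$ is an arbitrary regular, strongly local Dirichlet form.

\begin{prop}\label{p-exponent}
Let $M$ have topological dimension at least two, let $m$ be a finite measure with full support, and let $\gamma<1$. Then no regular, strongly local Dirichlet form on $L^2(M,m)$ satisfies $\norm{P_t}_{1\to\infty}\le Ct^{-\gamma}$ for all $t\le1$.
\end{prop}

\begin{proof}
There is a continuous map $M\to\R^2$ with a stable value, that is, a value taken by all uniformly close maps \cite[Theorem VI.2]{HW}. By regularity and rescaling, we find $f,g\in\F\cap C(M)$ such that the image of $(f,g)$ contains $[0,1]^2$. Let $\chi\ge0$ be a smooth function supported in $(0,1)$, with maximum $1$.

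The $k^2$ functions $\chi(kf-i)\chi(kg-j)$, $0\le i,j<k$, have disjoint supports and maximum $1$. By the chain rule, their energies sum to at most $Ck^2$. So one of them, say $u$, satisfies $\E(u)\le C$ and $\norm u_2\le C/k$. The assumed bound gives $\norm{P_s}_{2\to\infty}\le Cs^{-\gamma/2}$, and the spectral theorem gives $\norm{LP_su}_2\le s^{-1/2}\E(u)^{1/2}$. Hence
\[
1=\norm u_\infty\le\norm{P_tu}_\infty+\int_0^t\norm{LP_su}_\infty\,ds\le Ct^{-\gamma/2}k^{-1}+Ct^{(1-\gamma)/2}.
\]
Letting $k\to\infty$ and then $t\to0$, we reach a contradiction.
\end{proof}

The next example is in the spirit of the continuum of Banakh and Nowak \cite{BN}.

\begin{prop}\label{p-ladder}
There are a Peano continuum $M\subset\R^2$ and a probability measure $\mu$ on $M$ with full support such that $\tr P_t=\infty$ for all $t>0$, for every regular, strongly local Dirichlet form on $L^2(M,\mu)$. In particular, $P_t$ never has a bounded kernel.
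\end{prop}

\begin{proof}
Choose integers $b_n$ such that $b_{n+1}\ge\exp(B_n^2)$, where $B_0=1$ and $B_n=b_1\cdots b_n$. The \emph{column} of level $0$ is $[0,1]$. Divide each column of level $n-1$ into $2b_n-1$ equal intervals. These are alternately closed columns of level $n$ and open \emph{gaps} of level $n$. Let $\mathbf C$ be the resulting Cantor set. Over each gap of level $n$ place $n+1$ horizontal segments, called \emph{rungs}, at the heights $0,1/n,\dots,1$. Let $M$ be the union of $\mathbf C\times[0,1]$ and all rungs.

The set $M$ is compact and connected. If $\Pi$ is a column of level $n$ and $J\subset[0,1]$ is a closed interval of length $1/n$, then $M\cap(\Pi\times J)$ is connected, since it contains a rung over every gap in $\Pi$. So $M$ is a finite union of arbitrarily small continua, and hence a Peano continuum. Let $\mu$ be the probability measure which is uniform on each rung of level $n$ and gives it mass $c_0n^{-3}/B_n$.

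Given the form, choose $f\in\F\cap C(M)$ with $f\le0$ at height $0$ and $f\ge1$ at height $1$. Say that an interval $J$ \emph{bridges} a gap if $f$ maps one of its rungs into $J$. Fix $n_0\geq1$ and a column of level $n_0$. Each gap of level $n_0+1$ has $n_0+2$ rungs. Hence there is an open interval $J\subset(0,1)$ of length $1/(2n_0+4)$ which bridges at most half of the gaps of level $n_0+1$ in this column. For $k\ge1$, let $J_k$ be the open interval concentric with $J$ of length $(1+1/k)|J|/2$.

Call a column of level $n$ \emph{good} if $J_{n+1}$ bridges at least two thirds of its gaps of level $n+1$. The column chosen above is not good. On the other hand, $f$ is uniformly continuous, and on every vertical segment it takes as a value the midpoint of $J$. So all columns of sufficiently high level are good. Therefore there is a column of some level $n\ge n_0$ which is not good, although all its subcolumns of level $n+1$ are good.

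Let $\chi$ be a function with compact support in $J_{n+1}$, equal to $1$ on $J_{n+2}$, with Lipschitz constant at most $Cn^3$. More than $(b_{n+1}-1)/3$ gaps of level $n+1$ in this column are not bridged by $J_{n+1}$. Every rung over such a gap contains a subinterval on which $\chi\circ f$ vanishes. Cutting there, we write $\chi\circ f$ as a sum of at least $b_{n+1}/3$ functions $u_i$ with disjoint supports. Each $u_i$ agrees with $\chi\circ f$ over at least one good subcolumn. By regularity $u_i\in\F$, and by locality
\[
\sum_i\E(u_i)=\E(\chi\circ f)\le Cn^6 .
\]
Each $u_i$ equals $1$ on at least $\frac23(b_{n+2}-1)$ rungs of level $n+2$, so $\norm{u_i}_2^2\ge cn^{-3}/B_{n+1}$. Here $c$ and $C$ do not depend on $n_0$. Thus at least $b_{n+1}/6$ of these orthogonal functions satisfy $\E(u_i)\le Cn^9B_n\norm{u_i}_2^2$. By the spectral theorem and Jensen's inequality,
\[
\tr P_t\ge\tfrac16\,b_{n+1}\exp(-Ctn^9B_n)\ge\tfrac16\exp(B_n^2-Ctn^9B_n).
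\]
Since $B_n\ge3^n$ and $n_0$ is arbitrary, the trace is infinite.
\end{proof}

\begin{rem}\label{r-subg}
By Theorem \ref{t-density}(a), the continuum of Proposition \ref{p-ladder} has infinite box dimension in every geodesic metric which induces its topology. On the other hand, if a symmetric diffusion satisfies full two-sided sub-Gaussian bounds with respect to a doubling measure, then the metric is bi-Lipschitz equivalent to a geodesic one; see \cite[Theorem 2.11]{Mur1} and \cite[Proposition A.1]{KM}. That geodesic metric would be doubling. So no metric and measure on this continuum admit such bounds, although Theorems \ref{t-main} and \ref{t-density}(b) apply to it.
\end{rem}

\end{document}
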